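# An inverse theorem for the Gowers norms on all finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Szegedy extended the Gowers norms to non-commutative groups. We prove an inverse theorem for these norms, of every order and uniformly over all finite groups. A bounded function with large $U^{k+1}$ norm correlates, on a coset of a normal subgroup of bounded index, with a nilsequence of bounded complexity whose degree depends only on $k$. For $U^3$, degree 2 suffices. For $k\ge3$, in contrast with the abelian case, degree $k$ does not suffice. The method also shows that a finite group in which a commutator of fixed length is trivial with probability at least $\varepsilon$ has a nilpotent subgroup of bounded index and bounded class.

## 1. Introduction

Let $G$ be a finite group. For $h\in G^n$ and $v\in\{0,1\}^n$ put $h^v=h_1^{v_1}\cdots h_n^{v_n}$. Szegedy [Sz] calls $(xh^v)_v$ a *cube*. He shows that
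$$\|f\|_{U^n(G)}^{2^n}=\mathbb E_{x,h}\prod_{v\in\{0,1\}^n}\mathcal C^{|v|}f(xh^v)$$
defines an increasing sequence of norms for $n\ge2$, where $\mathcal C$ is complex conjugation. These norms are the motivation for his theory of groupspaces. The basic question about them is the inverse problem: which functions have large norm?

### Previous results

The $U^2$ norm is described by representation theory. For higher norms on abelian groups, the inverse theorem is due to Green, Tao and Ziegler [GTZ] for cyclic groups, and to Bergelson, Tao and Ziegler [BTZ, TZ] for $\mathbb F_p^n$. Jamneshan and Tao [JT] treated $U^3$ on all finite abelian groups. Their conjecture for all orders was recently proved by Candela, González-Sánchez and Szegedy [CGS].

Candela and Szegedy [CS] proved an inverse theorem that covers nilpotent groups. It concerns different seminorms, built from Host–Kra cubes, which by construction see only a nilpotent quotient. I know of no earlier inverse theorem for Szegedy's norms on general finite groups, even for $U^3$.

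### Nilsequences

For a filtered group $(L_i)_{i\ge0}$, the Host–Kra group $\mathrm{HK}^n(L)\le L^{\{0,1\}^n}$ is generated by the maps that equal some $a\in L_i$ on a face of codimension $i$ and equal $1$ elsewhere. A finite group $H$ always carries its lower central series: $H_0=H$ and $H_i=\gamma_i(H)$. The cubes of a filtered nilmanifold $X=L/\Gamma$ are the images of elements of $\mathrm{HK}^n(L)$.

A map $p:H\to X$ is *polynomial* if it sends each $\mathrm{HK}^n(H)$ to cubes of $X$. This is the same as being a groupspace morphism in the sense of [Sz]; see Remark 6.2.

A *nilsequence of degree $s$* on $H$ is a function $\Phi\circ p$, where $p$ is polynomial, $X$ has degree at most $s$, and $\Phi:X\to\mathbb C$ is Lipschitz and 1-bounded (that is, $|\Phi|\le1$). *Bounded complexity* means that $X$ comes from a finite list of Riemannian nilmanifolds and that the Lipschitz constant is bounded.

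### New results

Throughout, $k\ge1$ and $0<\delta,\varepsilon\le1/2$. The letter $C$ denotes constants depending only on $k$. Put
$$m=k+1,\qquad c=5k(k+1),\qquad s=kc.$$

**Theorem 1 (inverse theorem).** Let $G$ be any finite group and let $f:G\to\mathbb C$ be 1-bounded with $\|f\|_{U^{k+1}}\ge\delta$. Then there are a normal subgroup $H$ of index at most $\exp(\delta^{-C})$, an element $x_0\in G$, and a nilsequence $\psi$ on $H$ of degree $s$ and complexity bounded in terms of $k,\delta$, such that
$$\big|\mathbb E_{h\in H}f(x_0h)\overline{\psi(h)}\big|\ge\delta^{C}.$$
Conversely, suppose a 1-bounded $f$ has such a correlation of size $\eta$ with a nilsequence $\psi$ of degree $t\ge1$. Then $\|f\|_{U^{t+1}}$ has a positive lower bound depending only on $t$, $\eta$, $[G:H]$ and the complexity of $\psi$.

The main step is the following quantitative statement. For $N\trianglelefteq G$, let $E_N$ denote averaging over cosets of $N$.

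**Theorem 2 (only virtually nilpotent quotients matter).** For every 1-bounded $f$ on a finite group $G$ there is $H\trianglelefteq G$ of index at most $\exp(\varepsilon^{-C})$ such that
$$\|f-E_{\gamma_{c+1}(H)}f\|_{U^{k+1}}\le\varepsilon .$$

In both theorems, the bound on the index of the normal subgroup is optimal apart from the value of $C$ (Remark 6.3).

**Theorem 3 (the degree).**

(a) For $k=2$, Theorem 1 holds with degree $2$ and index $O_\delta(1)$.

(b) For each $k\ge2$ there is $\delta_k>0$ with the following property. For every $I$ there are a finite group $G$ and $f:G\to\{\pm1\}$ with $\|f\|_{U^{k+1}}\ge\delta_k$, such that $f$ is orthogonal to every nilsequence of degree less than $2k-2$ on every coset of every subgroup of index at most $I$.

Thus the direct analogue of the abelian theorem holds for $U^3$ and fails from $U^4$ onwards.

The $\mathrm{VC}_k$-dimension of $A\subseteq G$ is the largest $d$ such that some box $S_1\times\dots\times S_k$ with all $|S_i|=d$ is shattered by the sets $\{(a_1,\dots,a_k):a_1\cdots a_kb\in A\}$, $b\in G$.

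**Corollary 4.** If $A\subseteq G$ has $\mathrm{VC}_k$-dimension at most $d$, then $1_A$ is within $\varepsilon$ in $L^1$ of a linear combination of degree-$s$ nilsequences on cosets of normal subgroups, extended by zero. The number of terms, the coefficients, the indices and the complexities are bounded in terms of $k,d,\varepsilon$.

Structure theorems for such sets, with finer conclusions, were known for $k=1$ [CPT] and for $k=2$ in $\mathbb F_p^n$ [TW].

The method also applies to probabilistically nilpotent groups. Commutators are left-normed.

**Theorem 5.** If $G$ is finite and $\mathbb P([x_0,\dots,x_k]=1)\ge\varepsilon$, then $G$ has a nilpotent normal subgroup of index $O_{k,\varepsilon}(1)$ and class at most $2^{k+1}-2$.

The structure of these groups was asked about by Shalev [Sh], by Martino, Tointon, Valiunas and Ventura [MTVV], and by Green (see [ES]). The case $k=1$ is due to P. Neumann [N]. Shalev treated groups with boundedly many generators. Eberhard and Shumyatsky [ES] settled $k=2$, with the sharp class 4, and left $k\ge3$ open.

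### Method and inputs

Taking derivatives of $f$ and applying Jordan's theorem produces subgroups of bounded index. The difficulty is that they depend on the parameters of the derivatives, so their intersection may be tiny.

To remove this dependence, we write a parameter as a product of $m$ independent factors. This relates its subgroup to $m$ other subgroups, each independent of it. A commutator expansion then shows that one fixed subgroup acts nilpotently for most parameters (Lemma 5.1).

Theorem 2 uses only Jordan's theorem and elementary arguments. To produce nilsequences we use the following known result. Define
$$\|f\|_{\mathrm{HK}^n(K)}^{2^n}=\mathbb E_{q\in \mathrm{HK}^n(K)}\prod_v\mathcal C^{|v|}f(q_v).$$
This is a translation-invariant seminorm [CS].

**Theorem A** ([CS, Theorem 1.6] with [CGS, Theorem 1.1]). Let $K$ be a finite nilpotent group of class at most $t$. Let $f$ be 1-bounded with $\|f\|_{\mathrm{HK}^{t+1}(K)}\ge\eta$. Then $|\langle f,\psi\rangle|\ge\eta^{2^{t+1}}/4$ for some nilsequence $\psi$ of degree $t$ and complexity bounded in terms of $t,\eta$.

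Indeed, [CS] gives correlation $\eta^{2^{t+1}}/2$ with $X$ replaced by one of finitely many $t$-step compact nilspaces of finite rank. By [CGS], each of these has a continuous injective morphism into a nilmanifold of degree $t$. By compactness, the Lipschitz functions that occur are uniformly approximated by restrictions of 1-bounded functions with bounded Lipschitz constant.

The preprint [CGS] is used only to replace nilspaces by nilmanifolds.

## 2. Functions of low arity

Norms and inner products use uniform probability measures. We write $a^b=b^{-1}ab$ for group elements $a,b$.

If $x=a_{1,0}\cdots a_{n,0}$, then
$$a_{1,v_1}\cdots a_{n,v_n}=xh^v,\qquad h_i=(a_{i,0}^{-1}a_{i,1})^{a_{i+1,0}\cdots a_{n,0}}.\tag{1}$$
For fixed $a_{i,0}$, independent uniform $a_{i,1}$ give a uniform $h$. So, as observed in [Sz], $\|f\|_{U^n}$ is the box norm of $f(a_1\cdots a_n)$. The standard box norm inequalities give
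$$\Big|\mathbb E_{x,h}\prod_vf_v(xh^v)\Big|\le\prod_v\|f_v\|_{U^n},\qquad \Big|\mathbb E_a f(a_1\cdots a_n)\prod_{i=1}^nb_i(a)\Big|\le\|f\|_{U^n},\tag{2}$$
where each $b_i$ is 1-bounded and does not depend on $a_i$.

The *dual function* of $(f_v)_{0\ne v\in\{0,1\}^n}$ is
$$\mathcal D_n(f_v)(x)=\mathbb E_h\prod_{v\ne0}f_v(xh^v)=\mathbb E_h\prod_{v\neq0}f_v(h^vx).\tag{3}$$
The second equality follows by conjugating each $h_i$ by $x$.

Call a function of several variables *$k$-ary* if it is a convex combination of products of 1-bounded functions, each depending on at most $k$ of the variables. Let $\mathcal A_M(G)$ be the set of $g:G\to\mathbb C$ for which $g(a_1\cdots a_M)$ is $k$-ary.

This set is closed under products, complex conjugation, convex combinations, left and right translations, and pullback by homomorphisms. It decreases with $M$, and $\mathcal A_k$ consists of all 1-bounded functions. By (2),
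$$|\langle f,g\rangle|\le\|f\|_{U^m}\qquad\text{for all } f \text{ and all } g\in\mathcal A_m.\tag{4}$$

**Lemma 2.1.** If $M\ge k$ and all $g_v\in\mathcal A_M$, then $\mathcal D_m(g_v)\in\mathcal A_{M+1}$.

*Proof.* Split $x=a_1\cdots a_{M+1}$ into $m$ nonempty consecutive blocks, and use the block products as the $a_{i,0}$ in (1). Fix the $a_{i,1}$. For $v\ne0$, the argument of $g_v$ has at least one block replaced by a constant. After absorbing constants into neighbouring factors, it is a product of at most $M$ factors, each depending on at most one $a_j$. So each $g_v$ contributes a $k$-ary function. Multiply these and average over the $a_{i,1}$. ∎

The next proof uses the device known as stashing; see [Ma].

**Lemma 2.2.** Let $M\ge k$. If $f$ is 1-bounded and $\|f\|_{U^m}\ge\delta$, then there are $g_v\in\mathcal A_M$ with $|\langle f,\mathcal D_m(g_v)\rangle|\ge\delta^{O_{k,M}(1)}$.

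*Proof.* For $M=k$ take $g_v=\mathcal C^{|v|+1}f$. Assume the lemma for $M$.

Suppose that $\Lambda=\mathbb E\prod_vf_v(xh^v)$ has modulus at least $\eta$, with all $f_v$ 1-bounded. Fix $v\ne0$ and write $\Lambda=\langle f_v,u\rangle$, where $u$ is 1-bounded and determined by the other functions. Then $\langle u,u\rangle\ge\eta^2$. This inner product is $\Lambda$ with $f_v$ replaced by $u$, so (2) gives $\|u\|_{U^m}\ge\eta^2$.

By the hypothesis and Lemma 2.1, $u$ has correlation $\eta^{O_{k,M}(1)}$ with a member of $\mathcal A_{M+1}$. Replace $f_v$ by that member. Starting from $f_v=\mathcal C^{|v|}f$, do this once for each $v\ne0$. ∎

## 3. Normal subgroups

Normal subgroups of any group satisfy
$$[XY,Z]=[X,Z][Y,Z],\qquad [X,Y]=[Y,X]\le X\cap Y.\tag{5}$$
So an iterated commutator of products of normal subgroups can be expanded. Also, deleting an entry after the first can only enlarge an iterated commutator. We write $[X,{}_rY]$ for $[X,Y,\dots,Y]$ with $r$ copies of $Y$.

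**Lemma 3.1.** Let $(A_y)_{y\in Y}$ be a finite family of normal subgroups of $G$, each of index at most $J$. Let $Q\ge1$ and $\eta>0$. There is $H\trianglelefteq G$ of index at most $Q^{(\log_2J)/\eta}$ such that every $L\trianglelefteq G$ of index at most $Q$ satisfies
$$\mathbb P_y(H\le LA_y)\ge1-\eta.$$

*Proof.* Start with $H=G$. Whenever some $L$ violates the conclusion, replace $H$ by $H\cap L$. If $H\not\le LA_y$, then $(H\cap L)A_y$ is a proper subgroup of $HA_y$. So each replacement increases $\mathbb E_y\log_2[G:HA_y]$ by more than $\eta$. This quantity lies in $[0,\log_2J]$. ∎

## 4. Representations of a normal subgroup

Fix $N\trianglelefteq G$. The *weight* of a set $\Sigma\subseteq\operatorname{Irr}(N)$ is $\sum_{\rho\in\Sigma}d_\rho^2$, where $d_\rho=\dim\rho$. With $\kappa_\Sigma=\sum_{\rho\in\Sigma}d_\rho\overline{\chi_\rho}$, define
$$P_\Sigma u(x)=\mathbb E_{n\in N}\kappa_\Sigma(n)u(nx),\qquad P'_\Sigma u(x)=\mathbb E_{n\in N}\kappa_\Sigma(n)u(xn).$$
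These are orthogonal projections that act separately on each coset of $N$. They project $n\mapsto u(nx)$ and $n\mapsto u(xn)$, respectively, onto the span of the matrix coefficients of $\Sigma$.

We use three simple facts.

- If $u$ is 1-bounded and $\Sigma$ has weight at most $w$, then $|P_\Sigma u|\le\sqrt w$, by Cauchy–Schwarz.
- If $K\trianglelefteq G$ and $K\le N$, then $E_K=P_{\{\rho:\,K\le\ker\rho\}}$.
- $G$ acts on $\operatorname{Irr}(N)$ by ${}^x\rho(n)=\rho(x^{-1}nx)$. On the coset $Nx$ we have $P'_\Sigma=P_{{}^x\Sigma}$.

**Lemma 4.1.** Let $u(x)=\mathbb E_{h\in G}f(xh)b_h(x)$, where $f$ and the $b_h$ are 1-bounded and each $b_h$ is constant on cosets of $N$. Then $\|u-P_\Sigma u\|_2\le\varepsilon$ for some $\Sigma$ of weight at most $\varepsilon^{-4}$. The same holds with $f(hx)$ and $P'_\Sigma$ in place of $f(xh)$ and $P_\Sigma$.

*Proof.* Define $T:L^2(G)\to L^2(N)$ by $T\beta(n)=\mathbb E_zf(nz)\beta(z)$. For each $x$, the function $n\mapsto u(nx)$ equals $T\beta_x$, where $\beta_x(z)=b_{x^{-1}z}(x)$ is 1-bounded.

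The positive operator $TT^*$ has trace at most 1 and commutes with right translations of $N$. Let $W$ be the sum of its eigenspaces with eigenvalue greater than $\varepsilon^2$. Then $W$ is right-invariant, $\dim W\le\varepsilon^{-2}$, and each $T\beta_x$ is within $\varepsilon$ of $W$. Take $\Sigma$ to be the set of irreducible constituents of $W$.

The second statement follows by symmetry. ∎

**Lemma 4.2.** If $\Sigma,\Sigma'$ have weight at most $w$, there is a $G$-invariant set $\Theta$ of weight at most $w^3\varepsilon^{-2}$ such that every 1-bounded $u$ satisfies
$$\|u-P_\Theta u\|_2\le\|u-P_\Sigma u\|_2+\|u-P'_{\Sigma'}u\|_2+\varepsilon.$$

*Proof.* Let $\Theta$ be the union of the $G$-orbits that meet $\Sigma$ and have size at most $w^2\varepsilon^{-2}$. On $Nx$ we have $P_\Sigma P'_{\Sigma'}=P_{\Sigma\cap{}^x\Sigma'}$.

For $\rho\in\Sigma\setminus\Theta$ and $\sigma\in\Sigma'$, the probability that ${}^x\sigma=\rho$ is at most $\varepsilon^2w^{-2}$. So $\Sigma\cap{}^x\Sigma'\subseteq\Theta$ outside a proportion $\varepsilon^2$ of the cosets. Hence $\|(1-P_\Theta)P_\Sigma P'_{\Sigma'}u\|_2\le\varepsilon$. The triangle inequality finishes the proof. ∎

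**Lemma 4.3.** Let $\Theta$ be $G$-invariant of weight at most $w$, and put $R=\bigcap_{\rho\in\Theta}\ker\rho\trianglelefteq G$. There is $A\trianglelefteq G$ of index at most $\exp(O(w^3))$ with $[N,A,A,A]\le R$.

*Proof.* The algebra $\mathfrak A=\bigoplus_{\rho\in\Theta}\operatorname{End}(V_\rho)$ is a quotient of $\mathbb C[N]$ of dimension at most $w$. The group $G$ acts on it by conjugation, and $N/R$ embeds in its units.

By Jordan's theorem with Schur's bound [CR, §36], the image of $G$ in $GL(\mathfrak A)$ has an abelian normal subgroup of index $\exp(O(w^3))$. Let $A$ be its preimage, intersected with the kernel of the permutation action on $\Theta$.

Then $[A,A]$ acts trivially on $\mathfrak A$. So $[N,A,A]\le N\cap[A,A]$ maps into the centre of $\mathfrak A$. The centre is spanned by the identities of the blocks, so $A$ fixes it pointwise. ∎

## 5. Reduction to nilpotent groups

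Here $Y$ is a finite group of parameters. For a function $D$ on $G\times Y$ we write $D_y=D(\cdot,y)$. Norms of families are taken in $L^2(G\times Y)$.

**Lemma 5.1 (removing the parameter).** Let $N\trianglelefteq G$. Suppose that $D(x,\cdot)\in\mathcal A_m(Y)$ for every $x\in G$. For each $y$, let $\Theta_y\subseteq\operatorname{Irr}(N)$ be $G$-invariant of weight at most $w$, where $w\ge1$. Then there is $H\trianglelefteq G$ of index at most $\exp((w/\varepsilon)^C)$ such that $N'=[N,{}_{5m}H]$ satisfies
$$\|(1-E_{N'})P_{\Theta_y}D_y\|_2\le\varepsilon.$$

*Proof.* Lemma 4.3 gives subgroups $R_y$ and $A_y$, with $[G:A_y]\le J=\exp(O(w^3))$. Choose $H$ by Lemma 3.1, with
$$Q=J^{2^m},\qquad m\eta=\varepsilon^{2^{m+1}}w^{-2^{m-1}}.$$
Let $\Theta'_y$ consist of those $\rho\in\Theta_y$ that are nontrivial on $N'$, and put $\phi_y=P_{\Theta'_y}D_y$. We must show that $\|\phi\|_2\le\varepsilon$.

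Suppose not. By (4), applied in the group $Y$,
$$\varepsilon^2<\langle\phi,D\rangle\le\mathbb E_x\|\phi(x,\cdot)\|_{U^m(Y)}.$$
Let $q_v=a_{1,v_1}\cdots a_{m,v_m}$ be a random cube in $Y$. Jensen's inequality gives
$$\varepsilon^{2^{m+1}}<\mathbb E_q\Big(\mathbb E_x\prod_v\mathcal C^{|v|}\phi_{q_v}(x)\Big).\tag{6}$$
Since $|\phi|\le\sqrt w$, the inner average is nonzero with probability greater than $m\eta$.

Put $L_i=\bigcap_{v:\,v_i=1}A_{q_v}$. This subgroup has index at most $Q$ and does not depend on $a_{i,0}$. Given all variables other than $a_{i,0}$, the vertex $q_0$ is uniform in $Y$. So with probability at least $1-m\eta$,
$$H\le L_iA_{q_0}\qquad(1\le i\le m).\tag{7}$$
Fix a cube that satisfies (7) and has nonzero inner average in (6). Put $A=A_{q_0}$ and $K=\bigcap_{v\ne0}R_{q_v}$.

The factors in (6) with $v\ne0$ are $K$-invariant, so $E_K\phi_{q_0}\ne0$. Hence some $\rho\in\Theta'_{q_0}$ is trivial on $K$, and therefore on $KR_{q_0}$.

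On the other hand, (7) gives
$$N'\le[N,{}_5(L_1A),\dots,{}_5(L_mA)].$$
Expand the right side using (5). A term with at least three entries $A$ lies in $R_{q_0}$. Any other term has at least three entries $L_i$ for every $i$. It therefore lies in $R_{q_v}$ for every $v\neq0$, and so in $K$.

Thus $N'\le KR_{q_0}\le\ker\rho$. This contradicts the definition of $\Theta'_{q_0}$. ∎

**Proposition 5.2.** Let $0\le j\le k$. Let $F_v\in\mathcal A_{2^jm}(G\times Y)$ for $0\ne v\in\{0,1\}^{j+1}$, and put $D_y=\mathcal D_{j+1}(F_v(\cdot,y))$. There is $H\trianglelefteq G$ of index at most $\exp(\varepsilon^{-C})$ with
$$\|D-E_{\gamma_{5mj+1}(H)}D\|_2\le\varepsilon.$$

*Proof.* We induct on $j$, for all $Y$ simultaneously. If $j=0$, each $D_y$ is constant and $H=G$ works.

Let $j\ge1$. For $0\neq u\in\{0,1\}^j$ define
$$F'_u(x,y,h)=F_{(u,0)}(x,y)F_{(u,1)}(xh,y),\qquad F''_u(x,y,h)=F_{(0,u)}(x,y)F_{(1,u)}(hx,y).$$
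If $(x,y,h)$ is a product of $M$ triples, then $(xh,y)$ and $(hx,y)$ are products of $2M$ factors, each depending on one triple. So $F'_u$ and $F''_u$ lie in $\mathcal A_{2^{j-1}m}(G\times Y\times G)$.

Let $D'_{y,h}$ and $D''_{y,h}$ be their dual functions $\mathcal D_j$ in the variable $x$. The two forms of (3) give
$$D_y(x)=\mathbb E_hF_{(0,\dots,0,1)}(xh,y)\,D'_{y,h}(x)=\mathbb E_hF_{(1,0,\dots,0)}(hx,y)\,D''_{y,h}(x).\tag{8}$$

Apply the induction hypothesis to $D'$ and $D''$, with parameter group $Y\times G$. Let $H_1$ be the intersection of the two subgroups obtained, and put $N=\gamma_{5m(j-1)+1}(H_1)$. Replacing $D'$ by $E_ND'$, or $D''$ by $E_ND''$, changes (8) by at most $\varepsilon$ in $L^2$.

Lemma 4.1, applied for each $y$, now gives sets $\Sigma_y,\Sigma'_y$ of weight at most $\varepsilon^{-4}$ with
$$\|D_y-P_{\Sigma_y}D_y\|_2\le2\varepsilon,\qquad\|D_y-P'_{\Sigma'_y}D_y\|_2\le2\varepsilon.$$
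Lemma 4.2 gives $G$-invariant sets $\Theta_y$ of weight at most $\varepsilon^{-14}$ with $\|D_y-P_{\Theta_y}D_y\|_2\le5\varepsilon$.

Each $D(x,\cdot)$ is an average of products of members of $\mathcal A_m(Y)$, so it lies in $\mathcal A_m(Y)$. Lemma 5.1 therefore gives $H_2$ such that $N'=[N,{}_{5m}H_2]$ satisfies $\|D-E_{N'}D\|_2\le6\varepsilon$.

For $H=H_1\cap H_2$ we have $\gamma_{5mj+1}(H)\le N'$. Rescaling $\varepsilon$ completes the induction. ∎

**Proposition 5.3.** Let $f$ be 1-bounded with $\|f\|_{U^m}\ge\delta$. There are $H\trianglelefteq G$ of index at most $\exp(\delta^{-C})$ and $g\in\mathcal A_{2^{s+1}}(G)$, constant on cosets of $N=\gamma_{c+1}(H)$, such that $|\langle f,g\rangle|\ge\delta^C$. In particular $\|E_Nf\|_2\ge\delta^C$.

*Proof.* Lemma 2.2 with $M=2^{s+1}$ gives a dual function $D$ with $|\langle f,D\rangle|\ge\delta^{C}$. By Lemma 2.1, $D\in\mathcal A_M$. Apply Proposition 5.2 with $j=k$, trivial $Y$, and $\varepsilon=\delta^C/2$. Take $g=E_ND$, which is an average of translates of $D$. ∎

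**Proof of Theorem 2.** Start with $H=G$, and write $N=\gamma_{c+1}(H)$. If $\|f-E_Nf\|_{U^m}>\varepsilon$, apply Proposition 5.3 to $(f-E_Nf)/2$ and intersect $H$ with the resulting subgroup. The new subgroup $N_*\le N$ satisfies
$$\|E_{N_*}f\|_2^2-\|E_Nf\|_2^2=\|E_{N_*}(f-E_Nf)\|_2^2\ge\varepsilon^C.$$
So the process stops after at most $\varepsilon^{-C}$ steps. ∎

## 6. From Szegedy's cubes to Host–Kra cubes

Even in a nilpotent group the two kinds of cube differ. The next lemma connects them.

**Lemma 6.1.** Let $K$ be finite and nilpotent of class at most $c$. Let $n=kc+1$ and $g\in\mathcal A_{2^n}(K)$. Then $|\langle f,g\rangle|\le\|f\|_{\mathrm{HK}^n(K)}$ for every $f$.

*Proof.* List the subsets of $\{1,\dots,n\}$ as $S_1,\dots,S_{2^n}$ in order of nondecreasing size. All products over $S$ are taken in this order. Choose independent uniform elements $a_S\in K_{|S|}$. Then $x=\prod_Sa_S$ is uniform in $K$.

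The variables with $|S|>c$ are constant. The index sets of any $k$ of the other variables have a union that misses some $i\le n$. Hence $\overline{g(x)}$ is a convex combination of products $b_1\cdots b_n$, where $b_i$ is 1-bounded and depends only on the $a_S$ with $i\notin S$.

Apply Cauchy–Schwarz $n$ times to $\mathbb Ef(x)b_1\cdots b_n$. At step $i$, remove all copies of $b_i$ and duplicate all copies of the variables $a_S$ with $i\in S$. The result is
$$|\mathbb Ef(x)b_1\cdots b_n|^{2^n}\le\mathbb E\prod_v\mathcal C^{|v|}f(q_v),\qquad q_v=\prod_Sa_{S,v|_S},$$
where the $a_{S,\omega}\in K_{|S|}$, for $\omega\in\{0,1\}^S$, are independent and uniform. It remains to show that $q$ is uniform in $\mathrm{HK}^n(K)$.

Let $U_i$ be the group of maps that equal some $a\in K_{|S_i|}$ on the face $\{v:v|_{S_i}\equiv1\}$ and equal $1$ elsewhere. Put $\Gamma_i=\langle U_j:j\ge i\rangle$. Inclusion–exclusion for indicators of faces shows that $\Gamma_1=\mathrm{HK}^n(K)$. Also $[U_i,U_j]\le U_l$ when $S_l=S_i\cup S_j$, so each $\Gamma_i$ is normal in $\Gamma_1$.

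Thus $\Gamma_i=U_i^z\,\Gamma_{i+1}$ for every $z\in\Gamma_1$. By downward induction on $i$, an ordered product of independent uniform elements of arbitrary fixed conjugates of $U_1,\dots,U_{2^n}$ is uniform in $\Gamma_1$.

Condition on all $a_{S,\omega}$ with $\omega\not\equiv1$, and move the corresponding factors of $q$ to the left. This expresses $q$ as a fixed element of $\Gamma_1$ times such a product. ∎

**Proof of Theorem 1.** Take $H,N,g$ from Proposition 5.3. On some coset $x_0H$, the correlation of $f$ with $g$ is at least $\delta^C$. On $K=H/N$ define
$$\tilde f(hN)=E_Nf(x_0h),\qquad\tilde g(hN)=g(x_0h).\tag{9}$$
Choosing coset representatives shows that $\tilde g\in\mathcal A_{2^{s+1}}(K)$. By Lemma 6.1, $\|\tilde f\|_{\mathrm{HK}^{s+1}(K)}\ge\delta^C$. Apply Theorem A and pull the nilsequence back to $H$.

For the converse, let $\psi=\Phi\circ p$ with $X$ of degree at most $t$. On the compact set of $(t+1)$-cubes of $X$, the vertex $q_0$ is determined by the other vertices, and hence is a continuous function of them. By Stone–Weierstrass, $\overline{\Phi(q_0)}$ is uniformly within $\eta/2$ of a sum of $T$ products $\prod_{v\ne0}\Phi_v(q_v)$ with $|\Phi_v|\le1$. By compactness, $T$ is bounded in terms of $t$, $\eta$ and the complexity.

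Cubes of $H$ are Host–Kra cubes. So for one of these products,
$$\Big|\mathbb E_{x\in H,\,h\in H^{t+1}}f(x_0x)\prod_{v\ne0}\Phi_v(p(xh^v))\Big|\ge\frac{\eta}{2T}.$$
Translate each $\Phi_v\circ p$ to $x_0H$ and extend it by zero. If all vertices of a cube of $G$ other than $q_0$ lie in $x_0H$, then so does $q_0$. Hence (2) gives $\|f\|_{U^{t+1}(G)}\ge[G:H]^{-t-2}\eta/(2T)$. ∎

**Proof of Corollary 4.** Chernikov and Towsner [CT] proved that a $(k+1)$-ary relation of $\mathrm{VC}_k$-dimension at most $d$ agrees, outside a set of density $\varepsilon$, with a Boolean combination of $O_{k,d,\varepsilon}(1)$ relations that each depend on at most $k$ coordinates. Apply this to the relation $a_1\cdots a_{k+1}\in A$. By (2), there is $T=O_{k,d,\varepsilon}(1)$ such that
$$|\langle f,1_A\rangle|\le T\|f\|_{U^{k+1}}+\varepsilon\qquad\text{for all 1-bounded } f.$$

Let $\Psi$ be the set of all nilsequences on cosets, extended by zero, that satisfy the bounds of Theorem 1 for $\delta=\varepsilon/T$. Put $\tau=\delta^C\exp(-\delta^{-C})$.

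Suppose that $1_A$ has $L^1$ distance greater than $2\varepsilon$ from $\tau^{-1}\operatorname{conv}\Psi$. Hahn–Banach gives a 1-bounded $f$ with
$$1\ge\operatorname{Re}\langle f,1_A\rangle>2\varepsilon+\tau^{-1}\sup_{\psi\in\Psi}|\langle f,\psi\rangle|.$$
Then $\|f\|_{U^{k+1}}\ge\delta$, so the supremum is at least $\tau$. This is a contradiction.

Sampling $\lceil(\tau\varepsilon)^{-2}\rceil$ terms from the approximating convex combination costs at most a further $\varepsilon$. Now rescale $\varepsilon$. ∎

**Remark 6.2.** Suppose that $p:H\to X$ sends Szegedy's cubes to cubes. Then $p$ is polynomial.

To see this, let $\mathcal Q$ be the set of $q\in H^{\{0,1\}^n}$ such that $(v,u)\mapsto p(q_vq'_u)$ is a cube for every cube $q'$ of $H$, of any dimension. This set contains $1$ and is closed under right multiplication by constants. Using the cube $(t,u)\mapsto a^tq'_u$ and restricting to $t=v_i$ shows that it is also closed under right multiplication by $v\mapsto a^{v_i}$. These maps generate $\mathrm{HK}^n(H)$.

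**Remark 6.3.** On the alternating group $A_n$, $n\ge5$, let $f(x)=1_{x(1)=1}-1/n$. Since $1_{ab(1)=1}=\sum_j1_{a(j)=1}1_{b(1)=j}$, inequality (2) gives $\|f\|_{U^{k+1}}\ge\|f\|_{U^2}>n^{-3}$. The group is simple and perfect, and $f$ has mean zero. So for $\delta=\varepsilon=n^{-3}$, only $H=1$ works in Theorems 1 and 2. Its index is $n!/2$.

## 7. The degree

### Proof of Theorem 3(b)

The construction is inspired by the class 4 example in [ES, §2].

Put $r=k-1$ and $d=2r$. Let $V=U\oplus U'$, where $U$ and $U'$ are copies of $\mathbb F_2^n$. Let $\beta$ be the bilinear form on $V$ that is the dot product on $U\times U'$ and vanishes on the other three blocks.

In the tensor algebra of $V$, truncated above degree $d$, let $G$ be the group of elements with constant term 1. Let $\lambda$ be the linear functional that vanishes in degrees below $d$ and satisfies
$$\lambda(v_1v_2\cdots v_d)=\beta(v_1,v_2)\beta(v_3,v_4)\cdots\beta(v_{d-1},v_d).$$
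Put $f=(-1)^\lambda$.

*The norm is large.* Expand $\lambda(a_1\cdots a_{k+1})$ according to the degrees $e_1+\dots+e_{k+1}=d$ taken from the factors. If $e_i=0$, the term does not depend on $a_i$.

There are at most $2^d$ other terms. In each, the $r+1$ proper partial sums of the $e_i$ are distinct elements of $\{1,\dots,2r-1\}$, so one of them is even. The term therefore factors as $\alpha\alpha'$, where $\alpha$ and $\alpha'$ are $\mathbb F_2$-valued and each omits a variable. Since
$$\tfrac12(-1)^{\alpha\alpha'}=\tfrac14\big(1+(-1)^\alpha+(-1)^{\alpha'}-(-1)^{\alpha+\alpha'}\big),$$
we get $2^{-2^d}f\in\mathcal A_{k+1}$. By (4), $\|f\|_{U^{k+1}}\ge2^{-2^d}$.

*There is no correlation.* Let $[G:H]\le I$, and take $n\ge r+2\log_2I$. The degree 1 parts of elements of $H$ form a subspace $W\le V$ of codimension at most $\log_2I$. So we can choose $u_i\in W\cap U$ and $u_i'\in W\cap U'$, for $i\le r$, with $\beta(u_i,u'_j)=1_{i=j}$. Consider the Lie bracket
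$$\ell=[u_1,[u_1',u_2],[u_2',u_3],\dots,[u_{r-1}',u_r],u_r'].$$
The corresponding group commutator of lifts to $H$ is $z=1+\ell\in\gamma_d(H)$.

A monomial of $\ell$ has nonzero $\lambda$ only if it is a concatenation of the pairs $u_iu_i'$. In every monomial of $\ell$, the letter $u_i'$ is adjacent to $u_{i+1}$. Only $u_1u_1'u_2u_2'\cdots u_ru_r'$ meets both conditions, and it occurs once. So $\lambda(\ell)=1$, and $f(xz)=-f(x)$ for all $x$.

The map equal to $hz$ at one vertex and to $h$ elsewhere belongs to $\mathrm{HK}^d(H)$. In a nilmanifold of degree less than $d$, each vertex of a $d$-cube is determined by the others. So every nilsequence of degree less than $d$ satisfies $\psi(hz)=\psi(h)$, and is orthogonal to $f(x_0\,\cdot)$. ∎

### Proof of Theorem 3(a)

We first improve Lemma 4.3 for nilpotent groups.

**Lemma 7.1.** In Lemma 4.3, suppose that $G$ is nilpotent of class at most $c$. Then there is $A\trianglelefteq G$ of index $O_{c,w}(1)$ with $[N,A]\le R$.

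*Proof.* Let $\tilde G\le GL(\mathfrak A)$ be generated by left multiplications by $N$ and conjugations by $G$. It is a quotient of $N\rtimes G$, which embeds in $G\times G$. So it has class at most $c$.

Jordan's theorem gives an abelian normal subgroup $B\le\tilde G$ of index $e=O_w(1)$. Each automorphism $\tau$ of $B$ induced by $\tilde G$ satisfies $\tau^e=1$ and $(\tau-1)^c=0$. The first identity gives $e(\tau-1)\in(\tau-1)^2\mathbb Z[\tau]$. Iterating gives $e^c(\tau-1)=0$.

So the $e^c$-th powers in $B$ are central. As $B$ is generated by at most $w$ elements, the centre of $\tilde G$ has bounded index. Let $A$ consist of the elements of $G$ whose conjugation action is central in $\tilde G$. These actions commute with left multiplication by $N$, so $[N,A]\le R$. ∎

Now let $k=2$. By (4), the function $\tilde f$ in (9) has $U^3$ norm at least $\delta^C$. So we may assume that $G$ is nilpotent of class at most $c=30$. Normality in the original group is restored at the end by passing to the normal core and choosing one of its cosets.

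Take $D=\mathcal D_3(f_v)$ with $f_v=\mathcal C^{|v|+1}f$. Then $\langle f,D\rangle\ge\delta^8$ and $D\in\mathcal A_3$. Put $\varepsilon=\delta^8/14$. Define $D'_h$ and $D''_h$ as in (8), with trivial $Y$.

**Step 1.** *There is $H_1\trianglelefteq G$ of index $O_\delta(1)$ such that, for $N=[H_1,H_1]$, both $D'$ and $D''$ are within $2\varepsilon$ of their $N$-averages.*

By symmetry it suffices to treat $D'$ and then intersect two subgroups. The second form of (3) gives
$$D'_h(x)=\mathbb E_a\mu_h(a)F_h(ax),\qquad F_h(x)=f_{100}(x)f_{101}(xh),\qquad|\mu_h|\le1.$$
Apply Lemmas 4.1 and 7.1 with the normal subgroup equal to $G$, in which case $P=P'$. We get sets $\Theta_h\subseteq\operatorname{Irr}(G)$ of weight at most $w=\varepsilon^{-4}$ with $\|D'_h-P_{\Theta_h}D'_h\|_2\le\varepsilon$. We also get normal subgroups $A_h$ of index at most $J=O_\delta(1)$ with $[G,A_h]\le R_h$.

Choose $H_1$ by Lemma 3.1, with $Q=J^2$ and $2\eta=\varepsilon^8w^{-2}$. Let $\Theta'_h$ be the members of $\Theta_h$ that are nontrivial on $[H_1,H_1]$, and put $\phi_h=P_{\Theta'_h}F_h$. These projections commute with translations, so it suffices to prove $\|\phi\|_2\le\varepsilon$.

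If this fails, then $|\mathbb E_{x,z}\phi_{x^{-1}z}(x)\overline{f_{100}(x)f_{101}(z)}|>\varepsilon^2$. Apply Cauchy–Schwarz twice, as in Gowers's argument with additive quadruples [Go]. Then multiply all variables on the left by a random $t$. This gives
$$\varepsilon^8<\mathbb E_{x_0,x_1,z_0,z_1}\Big(\mathbb E_t\prod_{i,j\in\{0,1\}}\mathcal C^{i+j}\phi_{q_{ij}}(tx_i)\Big),\qquad q_{ij}=x_i^{-1}z_j.$$
Here $q$ is a uniformly random 2-cube.

Now argue as after (6), with $m=2$ and the same notation. We obtain a cube with $H_1\le L_1A$ and $H_1\le L_2A$, and a representation $\rho\in\Theta'_{q_0}$ trivial on $KR_{q_0}$. But
$$[H_1,H_1]\le[L_1,L_2][G,A]\le KR_{q_0},$$
which is a contradiction.

**Step 2.** By (8) and Lemmas 4.1 and 4.2, there is a $G$-invariant $\Theta\subseteq\operatorname{Irr}(N)$ of weight at most $\varepsilon^{-14}$ with $\|D-P_\Theta D\|_2\le7\varepsilon$. Take $A$ from Lemma 7.1 and put $H=H_1\cap A$.

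Then $[H,H]\le N\cap A$ and $[N,A]\le R$. So in each $\rho\in\Theta$, the group $[H,H]$ acts by a scalar character $\chi$ that is trivial on $\gamma_3(H)$.

Put $Q_\chi u(x)=\mathbb E_{n\in[H,H]}\overline{\chi(n)}u(nx)$. The sum of these orthogonal projections, over the at most $\varepsilon^{-14}$ characters that occur, fixes $P_\Theta D$. So it moves $D$ by at most $7\varepsilon$. Hence some $\chi$ satisfies $|\langle Q_\chi f,D\rangle|\ge\delta^C$.

Restrict to a suitable coset $Hx_0$ and use (4). The function $u(h)=Q_\chi f(hx_0)$ then satisfies $\|u\|_{U^3(H)}\ge\delta^C$.

By the proof of Lemma 6.1, a uniform element of $\mathrm{HK}^3(H)$ is a random cube multiplied by elements of $[H,H]$ placed on edges, and by an element of $\gamma_3(H)$ placed at a vertex. We have $u(hn)=\chi(n)u(h)$ for $n\in[H,H]$. So these extra factors cancel in the alternating product, and
$$\|u\|_{\mathrm{HK}^3(H)}=\|u\|_{U^3(H)}.$$

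Finally, $u$ is an average of unimodular multiples of translates of $E_{\gamma_3(H)}f(\cdot\,x_0)$. This function on $H/\gamma_3(H)$ therefore has $\mathrm{HK}^3$ seminorm at least $\delta^C$. Apply Theorem A with $t=2$. Conjugating by $x_0$ turns the right coset into a left coset. ∎

## 8. Proof of Theorem 5

Suppose the theorem fails for some $k,\varepsilon$. Let $G$ be a nonprincipal ultraproduct of counterexamples in which the required index tends to infinity. Give $G$ and its powers their Loeb measures.

Call a countable union of internal sets *$\sigma$-internal*. We use countable saturation: a countable cover of an internal set by internal sets has a finite subcover. It has two consequences.

- The $\sigma$-internal sets are closed under both quantifiers over internal sets.
- A $\sigma$-internal subgroup of positive measure has finite index, and is therefore internal.

Define normal subgroups $B_j$ as follows. Put $B_0=1$, and let $B_{j+1}/B_j$ consist of the elements of $G/B_j$ whose centralizer has finite index. Each $B_j$ is $\sigma$-internal, because $z\in B_{j+1}$ means that, for some $n$,
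$$\exists t_1,\dots,t_n\ \ \forall g\ \ \bigvee_i\ [z,t_ig]\in B_j.$$

By Fubini's theorem for Loeb measures and induction on $j$, the event $[x_0,\dots,x_{k-j}]\in B_j$ has positive measure. So $B_k$ is internal and has finite index.

**Claim.** Let $j\ge1$. Let $H\trianglelefteq G$ be internal and of finite index, with $\gamma_{e+1}(H)\le B_j$. Then there is another such subgroup $H_*$ with $\gamma_{2e+3}(H_*)\le B_{j-1}$.

Start with $H=B_k$ and $e=0$, and apply the claim $k$ times. This gives an internal normal subgroup of finite index and class at most $2^{k+1}-2$. By Łoś's theorem, that contradicts the choice of the groups. It remains to prove the claim.

Put $B=B_{j-1}$, $Y=H^{e+1}$ and $r=e+2$. For $y\in Y$, let $w(y)=[y_0,\dots,y_e]$, and let $W_y$ be its normal closure in $G$.

**Step 1: an internal family of centralizing subgroups.** The set
$$X=\{(y,g):[w(y)^t,g]\in B\text{ for all }t\in G\}$$
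is $\sigma$-internal. Each section $X(y)$ is a subgroup of finite index, since $w(y)\in B_j$.

Write $X$ as an increasing union of internal sets $X_n$ whose sections are symmetric and contain 1. Apply saturation first in $G$ and then in $Y$. It gives a single $n$ such that, for every $y$, some $n$ translates of $X_n(y)$ cover $G$.

In a finite group, a symmetric set $S\ni1$ of density at least $1/n$ satisfies $\langle S\rangle=S^{3n}$ [E, Lemma 2.1]. So the groups $\langle X_n(y)\rangle$ form an internal family. Their normal cores $A_y$ also form an internal family, with $[G:A_y]\le n!$ and
$$[W_y,A_y]\le B.$$

**Step 2: removing the parameter.** Write $y=t_1\cdots t_r$ with independent uniform $t_i\in Y$. Let $T$ be the list of all coordinates of the $t_i$.

The group $\gamma_{e+1}(\langle T\rangle)$ contains $w(y)$ and is normally generated by the elements $w(z)$ with $z\in T^{e+1}$. Since $e+1<r$, each such $z$ uses no coordinate of at least one $t_i$.

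Let $M_i$ be the product of the $W_z$, and $L_i$ the intersection of the $A_z$, over those $z$ that use no coordinate of $t_i$. Then $W_y\le M_1\cdots M_r$ and $[M_i,L_i]\le B$. By (5),
$$[W_y,L_1,\dots,L_r]\le B.$$

Each $L_i$ has index at most some $Q=Q(n,e)$ and is independent of $y$. Transfer Lemma 3.1 to the ultraproduct, with $r\eta<2^{-e-1}$. We obtain an internal $H_0\trianglelefteq G$ of finite index such that, with probability greater than $1-2^{-e-1}$, we have $H_0\le L_iA_y$ for all $i$. On this event,
$$[W_y,{}_rH_0]\le[W_y,L_1A_y,\dots,L_rA_y]\le B.$$

Put $Z_0=B$, and let $Z_{i+1}/Z_i$ be the centralizer of $H_0$ in $G/Z_i$. These are $\sigma$-internal normal subgroups. We have shown that
$$\mathbb P(w(y)\notin Z_r)<2^{-e-1}.\tag{10}$$

**Step 3: from most to all.** This is the standard gap argument for nilpotency probabilities. Let $\zeta_i$ be the preimage in $H$ of the $i$-th centre of $H/(H\cap Z_r)$. These subgroups are $\sigma$-internal, and hence measurable.

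Suppose that $\zeta_e\ne H$. Then $y_0\notin\zeta_e$ with probability at least $1/2$. If $z\notin\zeta_i$ and $i\ge1$, then $\{h\in H:[z,h]\in\zeta_{i-1}\}$ is a proper subgroup of $H$, so it has relative measure at most $1/2$. Thus $w(y)\notin\zeta_0$ with probability at least $2^{-e-1}$, contrary to (10).

Therefore $\gamma_{e+1}(H)\le Z_r$. It follows that $\gamma_{e+1+r}(H\cap H_0)\le B$, which proves the claim. ∎

## 9. What remains open

For $k\ge3$, the least degree that works in Theorem 1 lies between $2k-2$ and $5k^2(k+1)$. The bound on the complexity of the nilmanifolds is ineffective, because Theorem A is. Infinite compact groups are not treated here.

It is also natural to ask for an inverse theorem with $k$-step groupspaces as targets. Remark 6.2 and the proof of Theorem 3(b) apply to every nilspace, so for $k\ge3$ such a theorem must use groupspaces that are not nilspaces.
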